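\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title[Kadets components and spheres]{Kadets components and the uniform classification of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kalton and Ostrovskii asked whether every separable superreflexive space lies in the connected component of $\ell_2$ for the Kadets distance. We show that the separable uniformly convex spaces meet continuum many components. Moreover, neither these components nor the uniform homeomorphism classes of the unit spheres can be classified by the orbits of a Polish group action. The two classifications are linked by a form of Daher's Theorem in which Kadets closeness replaces interpolation. We also construct a twisted Hilbert space which is not uniformly curved, and so is not generated by complex interpolation of any couple around a Hilbert space.
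\end{abstract}

\maketitle

\section{Introduction}

The main source of uniform homeomorphisms between unit spheres is the following theorem of Daher \cite{Daher}, also found by Kalton (see \cite[Chapter 9]{BL}).

\begin{theorem}[Daher]\label{thm:daher}
If $(X_0,X_1)$ is a regular compatible couple of uniformly convex spaces, then the spheres of the complex interpolation spaces $X_\theta$, $0<\theta<1$, are mutually uniformly homeomorphic.
\end{theorem}

Kalton and Ostrovskii \cite{KO} proved that $\theta\mapsto X_\theta$ is also continuous for the Kadets distance $d_K$. Corr\^ea \cite{Correa} carried both results over to the discrete framework of Lindemulder and Lorist \cite{LL}.

For lattices these results give a complete picture. Pisier's extrapolation theorem \cite{PisierLattices} places a superreflexive function lattice and a Hilbert space in the interior of one scale. Hence the lattice lies in the Kadets component of $\ell_2$, and its sphere is uniformly homeomorphic to the Hilbert sphere. The second conclusion holds for wider classes of lattices \cite{OS,Chaatit}. Kalton's calculus \cite{KaltonDiff} is an infinitesimal counterpart: the twisted Hilbert spaces defined by real centralizers come from differentiating scales of lattices.

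Little is known without lattice structure. Kalton and Ostrovskii asked whether the component of $\ell_2$ contains all separable superreflexive spaces. Whether all their spheres are uniformly homeomorphic is the main open question of \cite{CFGT}, and the obstructions in \cite{Raynaud} and \cite{BGLMPS} were applied to spaces which are not superreflexive. Corr\^ea \cite{Correa} proposed to attack the classification of spheres by extending Pisier's extrapolation and Kalton's calculus.

We show that both classifications are wild. Fix a sequence $(n_l)_{l\in\N}$ of positive integers which takes every value infinitely often. Let $\J$ be the ideal of subsets of $\N$ on which $(n_l)$ is bounded.

\begin{theorem}\label{thm:main}
There is a separable uniformly convex space with closed infinite dimensional subspaces $X[\alpha]$, $\alpha\subset\N$, such that $X[\emptyset]$ is isomorphic to $\ell_2$ and the following are equivalent:
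\begin{enumerate}
\item $\alpha\triangle\beta\in\J$;
\item $X[\alpha]$ and $X[\beta]$ lie in the same Kadets component;
\item the spheres of $X[\alpha]$ and $X[\beta]$ are uniformly homeomorphic.
\end{enumerate}
Furthermore, $S_{X[\alpha]}$ embeds uniformly into $S_{X[\beta]}$ if and only if $\alpha\setminus\beta\in\J$.
\end{theorem}

The map $\alpha\mapsto X[\alpha]$ is Borel for the Effros structure. Identify $\alpha$ with the sequence of its traces on the sets $\{l:n_l=n\}$. Then (1) becomes the relation $E_1$ of eventual equality of sequences of reals. Kechris and Louveau \cite{KL} proved that $E_1$ is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group. Thus:

\begin{corollary}
The separable uniformly convex spaces meet continuum many Kadets components, and their spheres fall into continuum many uniform homeomorphism classes. Neither equivalence relation is Borel reducible to the orbit equivalence relation of a Borel action of a Polish group.
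\end{corollary}

In particular the question of Kalton and Ostrovskii has a negative answer. The passage from (2) to the uniform structure rests on a general fact. It shows that, up to $\ell_2$-sums and retracts, Kadets continuity alone accounts for Daher's Theorem.

\begin{theorem}\label{thm:stability}
Let $X$ be superreflexive. Suppose that $d_K(X,Y)<1/2$, or that $Y$ lies in the component of $X$. Then $Y$ is superreflexive, $B_X$ is a uniform retract of $B_{\ell_2(Y)}$, and $B_Y$ is a uniform retract of $B_{\ell_2(X)}$.
\end{theorem}

Our last result shows that Kalton's calculus does not extend to arbitrary twisted Hilbert spaces. Uniform curvature was introduced by Pisier \cite{PisierMemoir} and is recalled in Section \ref{sec:twisted}.

\begin{theorem}\label{thm:twisted}
There is a separable twisted Hilbert space $Z$ which is not uniformly curved. It is not isomorphic to a subspace of a quotient of a $\theta$-Hilbertian space. Nor is it isomorphic to a subspace of a quotient of the derived space at $\theta$ of a couple for which $X_\theta$ is isomorphic to a Hilbert space.
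\end{theorem}

Our spaces are built on expanders of large girth. Such a graph looks like a tree on small sets, and a tree carries useful Hilbertian norms, one for each of its ends. We glue these norms along a scale indexed by the size of the sets. The operators we use on the tree are a matrix version of those of Pytlik and Szwarc \cite{PS}. The use of expanders against uniform embeddings of spheres is well known \cite{Ozawa,Mimura,BGLMPS}.

\section{The Kadets distance}

All spaces are complex. The number $d_K(X,Y)$ is the infimum of the Hausdorff distances between $B_X$ and $B_Y$ over all linear isometric embeddings of $X$ and $Y$ into a common Banach space. Components are taken in the pseudometric space of separable Banach spaces.

A uniform space $A$ is a \emph{uniform retract} of $A'$ if there are uniformly continuous maps $\iota:A\to A'$ and $\rho:A'\to A$ with $\rho\iota=\mathrm{id}$. In that case $\iota$ is a uniform embedding. We write $\rad$ for the radial retraction onto the unit ball.

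We use Enflo's renorming theorem \cite{Enflo} and two criteria of James \cite{James}. If $X$ is not superreflexive, then for all $0<\theta<1$ and $n$ there are $x_1,\dots,x_n\in B_X$ and real-linear functionals $x_1^*,\dots,x_n^*$ of norm at most $1$ with
\begin{equation}\label{eq:james}
x_i^*(x_j)=\theta\quad(i\le j),\qquad x_i^*(x_j)=0\quad(i>j).
\end{equation}
In particular the convex hulls of $\{x_1,\dots,x_k\}$ and $\{x_{k+1},\dots,x_n\}$ are at distance at least $\theta$ for every $k$. Conversely, if $B_X$ contains arbitrarily long sequences with this separation property for some fixed $\theta>0$, then $X$ is not superreflexive.

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Suppose first that $X,Y\subset Z$ and that their balls are at Hausdorff distance less than $\delta<1/2$. A $\theta$-separated sequence in $B_Y$, in the above sense, yields a $(\theta-2\delta)$-separated sequence in $B_X$. So $Y$ is superreflexive.

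Let $\varphi:B_Y\to[0,1]$ be a multiple of the square of an equivalent uniformly convex norm. There is a function $\kappa>0$ such that
\[
\varphi\Big(\frac{y+y'}2\Big)\le\frac{\varphi(y)+\varphi(y')}2-\kappa(s)\quad\text{whenever }\|y-y'\|\ge s>0.
\]
Choose $\tau>0$ with $c=2(\delta+\tau)<1$. For $x\in B_X$ let $\Phi x$ be the minimizer on $B_Y$ of $h_x(y)=\|x-y\|+\tau\varphi(y)$. Then $\|x-\Phi x\|\le\delta+\tau$.

Since $|h_x-h_{x'}|\le\|x-x'\|$, we have $h_x(\Phi x')\le h_x(\Phi x)+2\|x-x'\|$. Evaluating $h_x$ at the midpoint, we see that $\|\Phi x-\Phi x'\|\ge s$ implies $\|x-x'\|\ge\tau\kappa(s)$. So $\Phi$ is uniformly continuous.

Define $\Psi:B_Y\to B_X$ in the same way. Then $Rx=(x-\Psi\Phi x)/c$ is a uniformly continuous map of $B_X$ into itself. As in the proof of the open mapping theorem,
\[
x=\sum_{k\ge0}c^k\,\Psi\Phi R^kx .
\]
Hence $x\mapsto(\Phi R^kx)_{k\ge0}$ and $(y_k)\mapsto\rad(\sum_kc^k\Psi y_k)$ exhibit $B_X$ as a uniform retract of the countable power $B_Y^{\N}$. The same holds with $X$ and $Y$ exchanged.

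Call two superreflexive spaces related if each ball is a uniform retract of the countable power of the other. This is an equivalence relation. By what we have proved, its classes are open and closed in the Kadets space, so they are unions of components. Finally, $B_Y^\N$ is a uniform retract of $B_{\ell_2(Y)}$ through the maps $(y_k)\mapsto(2^{-k-1}y_k)$ and $(u_k)\mapsto(\rad(2^{k+1}u_k))$.
\end{proof}

Write $X\sim Y$ if $X$ and $Y$ lie in the same component \emph{and} have uniformly homeomorphic spheres. The next lemma collects known facts from \cite{KO} and \cite[Chapter 9]{BL}.

\begin{lemma}\label{lem:sim}
\begin{enumerate}
\item If $X$ is isomorphic to $Y$ then $X\sim Y$. If $X\sim Y$ then $X\oplus W\sim Y\oplus W$.
\item If $Y$ is a closed subspace of a superreflexive space $Z$ then $Z\sim Y\oplus Z/Y$.
\item If $X$ is infinite dimensional, superreflexive and has an unconditional basis then $X\sim\ell_2$.
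\end{enumerate}
\end{lemma}

\begin{proof}
Two spheres are uniformly homeomorphic exactly when there is a positively homogeneous bijection between the spaces which, together with its inverse, is uniformly continuous on bounded sets. Convex combinations of two equivalent norms form a Kadets continuous path, and $X\mapsto X\oplus_\infty W$ is Kadets continuous. This gives (1).

For (2), let $q$ be the quotient map and take the norm of $Z$ uniformly convex. The lifting $\lambda$ of minimal norm is homogeneous and uniformly continuous on bounded sets. So $z\mapsto(z-\lambda qz,qz)$ is a bijection of the required kind. Inside $Z\oplus_\infty Z/Y$, the subspaces $\{(sz,qz):z\in Z\}$, $s>0$, are isomorphic to $Z$. Their balls converge to the ball of $Y\oplus_\infty Z/Y$ as $s\to0$.

In (3), Pisier's theorem \cite{PisierLattices} places a renorming of $X$ and $\ell_2$ in the interior of a scale of uniformly convex spaces. Apply Theorem \ref{thm:daher} and the Kadets continuity of the scale \cite{KO}.
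\end{proof}

\section{Hilbertian norms on a tree}

Let $e_0,\dots,e_{N-1}$ be the canonical basis of $\C^N$, and for $0<t\le1$ let $D_te_i=t^ie_i$. We need a nilpotent matrix which behaves on suitable vectors like a real number close to $1$.

\begin{lemma}\label{lem:matrix}
For every $\varepsilon>0$ there are $N=N(\varepsilon)$, a strictly lower triangular $N\times N$ matrix $M$, and $\xi,\eta\in\C^N$ with $\langle\eta,\xi\rangle=1$, which satisfy the following. Here $M_t=D_tMD_t^{-1}$.
\begin{enumerate}
\item $\|M_t\|\le t$ and $\|(I-\zeta M_t)(I-\bar\zeta M_t)^{-1}\|\le3$ for $0<t\le1$ and $|\zeta|=1$.
\item $\sum_{n\ge0}\|M^{*n}\xi\|^2\le4$ and $\sum_{n\ge0}\|(I-M^2)M^n\eta\|^2\le4$.
\item $\|(I-M^2)\eta\|^2+\sum_{n\ge0}\|(I-M^2)(I-M)M^n\eta\|^2\le\varepsilon^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\mathcal O=\{z:|z|+|\operatorname{Im}z|<1\}$ is open and convex, and it contains $(-1,1)$. For $z\in\mathcal O$ and $|\zeta|=1$,
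\[
|1-\zeta z|\le|1-\zeta\bar z|+2(1-|z|)\le3|1-\zeta\bar z|=3|1-\bar\zeta z|.
\]
Fix $0<r<1$ with $2(1-r)<\varepsilon^2$. By the Riemann mapping theorem there is a function $g$ with values in $\mathcal O$, analytic near the closed unit disc, such that $g(0)=0$ and $g(1)=r$.

Let $W$ be the shift $We_i=e_{i+1}$, $We_{N-1}=0$, and put $M=g(W)$. Then $M_t=g(tW)$. So (1) follows from von Neumann's inequality and the Schwarz lemma.

Let $e=N^{-1/2}\sum_ie_i$. We have $\|We-e\|=\|W^*e-e\|=N^{-1/2}$. Hence, for every $h$ analytic near the closed disc, $\|h(W)e-h(1)e\|\to0$ and $\|h(W)^*e-\overline{h(1)}e\|\to0$ as $N\to\infty$.

Put $\xi=(1-r^2)^{1/2}e$ and $\eta=(1-r^2)^{-1/2}e$. Since $\|M\|\le\max_{|w|\le1}|g(w)|<1$ independently of $N$, dominated convergence applies. The sums in (2) tend to $1$, and the left side of (3) tends to $(1-r^2)+(1-r)^2=2(1-r)$. Take $N$ large.
\end{proof}

Fix these data and let $\T$ be the $d$-regular tree, $d\ge3$. An end $\omega$ of $\T$ determines a parent map $p$, which moves each vertex one step towards $\omega$. For finitely supported $h:\T\to\C^N$ put
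\[
(Lh)(u)=(L_\omega h)(u)=h(u)-Mh(pu).
\]
Since $M^N=0$, the operator $L$ is a bijection on finitely supported functions, with
\begin{equation}\label{eq:inverse}
(L^{-1}b)(u)=\sum_{n<N}M^nb(p^nu).
\end{equation}
Also $D_tLD_t^{-1}=I-M_t\Pi$, where $\Pi h=h\circ p$, and
\begin{equation}\label{eq:small}
\|M_t\Pi\|_{\ell_2\to\ell_2}\le t\sqrt d .
\end{equation}

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item For any two ends, $\|D_tL_{\omega'}h\|_2\le3\|D_tL_\omega h\|_2$.
\item Let $h_v(u)=M^{\dist(u,v)}\eta$. Then $\|Lh_v\|_2\le2$, and $\|L(h_v-h_w)\|_2\le\varepsilon$ if $v$ and $w$ are adjacent.
\item $|\langle h(v),\xi\rangle|\le2\|Lh\|_2$ for all $h$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two parent maps agree off the geodesic $(u_i)_{i\in\mathbb Z}$ joining the two ends. On it they are the two opposite shifts. With $k_i=D_th(u_i)$, Plancherel's theorem and Lemma \ref{lem:matrix}(1) give
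\[
\sum_i\|k_i-M_tk_{i-1}\|^2\le9\sum_i\|k_i-M_tk_{i+1}\|^2 .
\]

(2) If $u$ is not of the form $p^nv$, then $\dist(pu,v)=\dist(u,v)-1$, so $(Lh_v)(u)=0$. On the other hand $(Lh_v)(p^nv)=(I-M^2)M^n\eta$ for $n\ge0$. One of two adjacent vertices is the parent of the other. So both estimates follow from Lemma \ref{lem:matrix}(2) and (3).

(3) By \eqref{eq:inverse}, $\langle h(v),\xi\rangle=\sum_n\langle(Lh)(p^nv),M^{*n}\xi\rangle$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Gluing along a graph of large girth}

The goal of this section is the following proposition. For an $m\times m$ matrix $U$, let $\|U\|_X$ denote the norm of $U\otimes I_X$ on $\ell_2^m(X)$, and let $\|U\|=\|U\|_{\C}$.

\begin{proposition}\label{prop:block}
Let $\varepsilon>0$, $N=N(\varepsilon)$, $d\ge3$ and $m\ge\max(N,256)$. For every finite connected $d$-regular graph $G$ of sufficiently large girth, with vertex set $V$, there is a finite dimensional normed space $E$ with the following properties.
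\begin{enumerate}
\item $\|U\|_E\le18\|U\|$ for every $m\times m$ matrix $U$.
\item There are $y_v\in S_E$, $v\in V$, such that $\|y_v-y_w\|\le44\varepsilon$ if $v,w$ are adjacent, and $\|y_v-y_w\|\ge1/44$ if $\dist(v,w)\ge N$.
\item There are subspaces $E=F_0\supset\dots\supset F_N=0$ such that each $F_i/F_{i+1}$ is $C$-isomorphic to a space with a $1$-unconditional basis, where $C$ is an absolute constant.
\end{enumerate}
\end{proposition}

Put $t_j=2^{-j/N}$ for $j\ge0$, so that
\begin{equation}\label{eq:step}
\|D_{t_j}z\|\le2\|D_{t_{j+1}}z\|\qquad(z\in\C^N).
\end{equation}
Fix $J\ge1$ with $t_J\sqrt d\le1/2$, and let $k=m^Jd^{N+2}$. A subset of $V$ is \emph{small} if it has at most $k$ points. We assume that the girth of $G$ exceeds $2kd^{N+1}$.

\subsection{Charts}
Let $\pi:\T\to G$ be the universal covering, and fix an end of $\T$. For $\Sigma\subset V$ let $\widehat\Sigma$ be the set of vertices within distance $N$ of $\Sigma$. A \emph{chart} of $\Sigma$ is a map $\sigma:\widehat\Sigma\to\T$ which preserves adjacency and satisfies $\pi\sigma=\mathrm{id}$.

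If $|\Sigma|\le2k$, then $\widehat\Sigma$ induces a forest, so $\Sigma$ has charts. On each connected component of $\widehat\Sigma$, two charts differ by an automorphism of $\T$. For $u\in\Sigma$, a chart maps the ball of radius $N$ about $u$ onto the ball of radius $N$ about $\sigma u$. If $f$ is a function on $V$, we write $\sigma_*f$ for the function equal to $f\circ\pi$ on $\sigma(\widehat\Sigma)$ and to zero elsewhere.

For $f:V\to\C^N$ and a chart $\sigma$ of $\Sigma$, define
\[
|f|_{\sigma,t}=\inf\{\|D_tLh\|_2:\ h\text{ finitely supported},\ h\circ\sigma=f\text{ on }\Sigma\}.
\]
This is a quotient of a Hilbertian norm, hence a Hilbertian seminorm. It depends only on $f|_\Sigma$.

For $b:V\to\C^N$ supported in $\Sigma$, let $\ext_\sigma b$ be equal to $(L^{-1}\sigma_*b)\circ\sigma$ on $\widehat\Sigma$ and to zero elsewhere. By \eqref{eq:inverse} it is supported within distance $N-1$ of $\Sigma$, and $\sigma_*\ext_\sigma b=L^{-1}\sigma_*b$.

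\begin{lemma}\label{lem:charts}
Let $\sigma,\sigma'$ be charts of small sets $\Sigma,\Sigma'$, and let $b$ be supported in $\Sigma$.
\begin{enumerate}
\item If $\Sigma\subset\Sigma'$ then $|f|_{\sigma,t}\le3|f|_{\sigma',t}$.
\item $|\ext_\sigma b|_{\sigma',t}\le9\|D_tb\|_2$, whether or not $\Sigma\subset\Sigma'$.
\item $|f|_{\sigma,t}\le(1+t\sqrt d)\|D_tf\|_{\ell_2(\Sigma)}$. If $t\le t_J$, then $\|D_t\ext_\sigma b\|_2\le2\|D_tb\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restricting $\sigma'$ to a chart of $\Sigma$ does not increase the seminorm, so we may assume $\Sigma=\Sigma'$. Let $K$ be a component of $\widehat\Sigma$. By \eqref{eq:inverse}, the values of $h$ on $\sigma(\Sigma\cap K)$ depend only on the values of $Lh$ on $\sigma(K)$. These sets are disjoint for different $K$. Hence $|f|_{\sigma,t}^2$ is the sum over $K$ of the squared seminorms defined by the sets $\Sigma\cap K$. On a single component, a change of chart amounts to a change of end, and Lemma \ref{lem:tree}(1) applies.

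(2) Let $f=\ext_\sigma b$ and let $\tau$ be a chart of $\Sigma\cup\Sigma'$. For a component $K$ of $\widehat\Sigma$, the function $\tau_*(f1_K)$ is the image of $L^{-1}\sigma_*(b1_K)$ under an automorphism of $\T$. So Lemma \ref{lem:tree}(1) gives
\[
\|D_tL\tau_*(f1_K)\|_2\le3\|D_tb\|_{\ell_2(K)}.
\]
The functions $L\tau_*(f1_K)$ are supported in the disjoint sets $\tau(K)$. Therefore $\|D_tL\tau_*f\|_2\le3\|D_tb\|_2$. This bounds the seminorm of $f$ for the chart of $\Sigma'$ obtained by restricting $\tau$. Now use (1).

(3) Both estimates follow from \eqref{eq:small}. For the first one take $h=\sigma_*(f1_\Sigma)$.
\end{proof}

\subsection{The norm}
Let $E$ be the space of all $f:V\to\C^N$. Put
\[
\|f\|_{(j)}=
\begin{cases}
\sup\{|f|_{\sigma,t_j}:\ \sigma\text{ a chart of a set of at most }m^j\text{ points}\},&j<J,\\
\|D_{t_j}f\|_2,&j\ge J,
\end{cases}
\]
and define
\[
\|f\|^2=\sum_{j\ge0}4^{-j}\|f\|_{(j)}^2 .
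\]
This is a norm. By parts (2) and (3) of Lemma \ref{lem:charts},
\begin{equation}\label{eq:ext}
\|\ext_\sigma b\|\le11\|b\|_2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:block}]
(1) Let $\|U\|\le1$, let $f^1,\dots,f^m\in E$, and put $g^a=\sum_cU_{ac}f^c$. It suffices to show that, for every $j$,
\begin{equation}\label{eq:shift}
\sum_a\|g^a\|_{(j)}^2\le81\sum_a\|f^a\|_{(j+1)}^2 .
\end{equation}
For $j\ge J$ this follows from \eqref{eq:step}.

Let $j<J$. Take charts $\sigma_1,\dots,\sigma_m$ of sets with at most $m^j$ points, and let $\sigma$ be a chart of their union. By Lemma \ref{lem:charts}(1), the fact that $|\cdot|_{\sigma,t_j}$ is Hilbertian, and \eqref{eq:step},
\[
\sum_a|g^a|_{\sigma_a,t_j}^2\le9\sum_a|g^a|_{\sigma,t_j}^2\le9\sum_a|f^a|_{\sigma,t_j}^2\le36\sum_a|f^a|_{\sigma,t_{j+1}}^2 .
\]
The union has at most $m^{j+1}$ points. So the last seminorm is at most $\|f^a\|_{(j+1)}$ if $j+1<J$. If $j+1=J$, it is at most $\frac32\|f^a\|_{(J)}$ by Lemma \ref{lem:charts}(3). Taking suprema gives \eqref{eq:shift}.

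(2) Let $x_v(u)=M^{\dist(u,v)}\eta$ for $u,v\in V$. Let $\sigma$ be a chart of the ball of radius $N+1$ about $v$, which is a small set. If $w$ is $v$ or a neighbour of $v$, then $x_w=\ext_\sigma b_w$, where $\sigma_*b_w=Lh_{\sigma w}$. By Lemma \ref{lem:tree}(2) and \eqref{eq:ext},
\[
\|x_v\|\le22,\qquad\|x_v-x_w\|\le11\varepsilon\quad(v,w\text{ adjacent}).
\]
Lemma \ref{lem:tree}(3) gives $\|f\|\ge\|f\|_{(0)}\ge\frac12|\langle f(v),\xi\rangle|$ for every $f$. In particular $\|x_v\|\ge1/2$. Also $x_w(v)=0$ when $\dist(v,w)\ge N$. So the vectors $y_v=x_v/\|x_v\|$ satisfy (2).

(3) Write $f=\sum_if_ie_i$ and let $F_i=\{f:f_0=\dots=f_{i-1}=0\}$. For $\phi:V\to\C$ let $\nu_j(\phi)=\sup_{|\Sigma|\le m^j}\|\phi\|_{\ell_2(\Sigma)}$ if $j<J$, and $\nu_j(\phi)=\|\phi\|_2$ if $j\ge J$. The norm
\[
\|\phi\|_{\Lambda_i}^2=\sum_{j\ge0}4^{-j}t_j^{2i}\nu_j(\phi)^2
\]
is $1$-unconditional. We show that $f\mapsto f_i$ identifies $F_i/F_{i+1}$ with $\Lambda_i$.

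Let $f\in F_i$. We claim that $t_{j+1}^i\nu_j(f_i)\le\|f\|_{(j+1)}$. This is clear if $j+1\ge J$. Otherwise let $|\Sigma_0|\le m^j$, and take a chart $\sigma$ of the set of vertices within distance $1$ of $\Sigma_0$. Restrict it to a chart of $\Sigma=\Sigma_0\cup\pi p\sigma(\Sigma_0)$, a set with at most $m^{j+1}$ points. Suppose that $h\circ\sigma=f$ on $\Sigma$ and $u\in\Sigma_0$. Since $M$ is strictly lower triangular, the $i$-th coordinate of $(Lh)(\sigma u)$ is $f_i(u)$. This proves the claim. With \eqref{eq:step} we obtain $\|f_i\|_{\Lambda_i}\le4\|f\|$.

Conversely, let $\phi:V\to\C$. Let $\Sigma^*$ carry $m^J$ entries of $\phi$ of largest modulus, and let $\sigma$ be a chart of $\Sigma^*$. Put
\[
f'=\ext_\sigma(\phi1_{\Sigma^*}e_i),\qquad f''=\phi1_{V\setminus\Sigma^*}e_i .
\]
Then $f=f'+f''$ belongs to $F_i$ and $f_i=\phi$. For $j\ge J$, Lemma \ref{lem:charts}(3) gives $\|f\|_{(j)}\le3t_j^i\nu_j(\phi)$.

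Let $j<J$. By \eqref{eq:inverse}, the values of $f'$ on a set of at most $m^j$ points depend on at most $Nm^j\le m^{j+1}$ entries of $\phi$. Replace the other entries by zero and apply Lemma \ref{lem:charts}(2). This gives
\[
\|f'\|_{(j)}\le9t_j^i\nu_{j+1}(\phi).
\]
The entries of $\phi$ outside $\Sigma^*$ have modulus at most $m^{-J/2}\|\phi\|_2$. Moreover $1+t_j\sqrt d\le2\cdot2^{J-j}$ and $t_j^i\le2^{J-j}t_J^i$. So Lemma \ref{lem:charts}(3) and $m\ge256$ give
\[
2^{-j}\|f''\|_{(j)}\le2\Big(\frac8{\sqrt m}\Big)^{J-j}2^{-J}t_J^i\|\phi\|_2\le2\cdot2^{j-J}\|\phi\|_{\Lambda_i}.
\]
Summing squares over $j$, we get $\|f\|\le C'\|\phi\|_{\Lambda_i}$ with $C'$ absolute.
\end{proof}

\section{Components and spheres}

\begin{lemma}\label{lem:sr}
There is $m_0$ such that $X$ is superreflexive whenever $\|U\|_X\le18\|U\|$ for all $m_0\times m_0$ matrices $U$.
\end{lemma}

\begin{proof}
The $m\times m$ matrix with entries $U_{ij}=1/(j-i)$ for $i\ne j$ and zero diagonal has norm at most $\pi$. If $X$ is not superreflexive, take $x_j,x_i^*$ as in \eqref{eq:james} with $\theta=1/2$. Then
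\[
m\|U\|_X\ge\sum_{i,j}U_{ij}x_i^*(x_j)=\frac12\sum_{i<j}\frac1{j-i}\ge\frac m2(\log m-1).
\]
For large $m$ this contradicts $\|U\|_X\le18\pi$.
\end{proof}

For a $d$-regular graph with adjacency matrix $Q$, let $T=Q/d-\mathbb E$, where $\mathbb E$ is the averaging projection onto the constants. We use the Ramanujan graphs of \cite{LPS} in the following form: for infinitely many $d$ there are connected $d$-regular graphs of arbitrarily large girth with
\begin{equation}\label{eq:lps}
\|T\|\le2/\sqrt d .
\end{equation}

We choose graphs $G_l$, with vertex sets $V_l$ and matrices $T_l$, and spaces $E_l$ by induction. Put $\varepsilon_l=1/n_l$ and $N_l=N(\varepsilon_l)$. Let $K_l\ge18$ bound the Banach--Mazur distances from $E_1,\dots,E_{l-1}$ to Hilbert spaces. Choose an admissible degree $d_l$ with $2K_l/\sqrt{d_l}\le1/l$, and choose
\[
m_l\ge\max(m_0,256,N_l,|V_1|,\dots,|V_{l-1}|).
\]
Let $G_l$ satisfy \eqref{eq:lps} and have girth large enough for Proposition \ref{prop:block} with the data $\varepsilon_l,d_l,m_l$. Let $E_l$ be the resulting space. Since $|V_l|\ge2d_l^{N_l+1}$, at least half of the pairs of vertices of $G_l$ are at distance at least $N_l$. Define
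\[
Y[\alpha]=\Big(\sum_{l\in\alpha}E_l\Big)_2,\qquad X[\alpha]=\ell_2\oplus_2Y[\alpha].
\]

The norm of a matrix on an $\ell_2$-sum is the supremum of its norms on the summands. So $X[\N]$ is superreflexive by Lemma \ref{lem:sr}. Moreover
\begin{equation}\label{eq:gap}
\|T_l\|_{\ell_2(X[\beta])}\le1/l\qquad\text{whenever }l\notin\beta .
\end{equation}
Indeed, on $E_k$ with $k<l$ we use the bound $K_l$, and on $E_k$ with $k>l$ we use Proposition \ref{prop:block}(1).

\begin{lemma}\label{lem:ideal}
If $\gamma\in\J$ then $X[\gamma]\sim\ell_2$.
\end{lemma}

\begin{proof}
The numbers $N_l$, $l\in\gamma$, are bounded. Take $\ell_2$-sums of the subspaces in Proposition \ref{prop:block}(3), with $F_i=0$ for $i>N_l$. We obtain a finite chain of closed subspaces of $Y[\gamma]$ whose successive quotients have unconditional bases. These quotients are superreflexive. By parts (1) and (2) of Lemma \ref{lem:sim}, $X[\gamma]$ is $\sim$-equivalent to the direct sum of these quotients and $\ell_2$. Part (3) finishes the proof.
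\end{proof}

\begin{lemma}\label{lem:noembed}
If $\alpha\setminus\beta\notin\J$ then $S_{X[\alpha]}$ does not embed uniformly into $B_{\ell_2(X[\beta])}$.
\end{lemma}

\begin{proof}
Let $\Phi:S_{X[\alpha]}\to B_{\ell_2(X[\beta])}$ be uniformly continuous, with modulus $\omega_\Phi$. Take $l\in\alpha\setminus\beta$ and put $f(v)=\Phi(y_v)$ for $v\in V_l$. The value of $f$ at any vertex is within $\omega_\Phi(44\varepsilon_l)$ of its average over the neighbours. By \eqref{eq:gap},
\[
\Big(\frac1{|V_l|}\sum_v\|f(v)-\mathbb Ef\|^2\Big)^{1/2}\le\omega_\Phi(44\varepsilon_l)+\frac1l .
\]
Hence there are $v,w$ at distance at least $N_l$ with
\[
\|\Phi(y_v)-\Phi(y_w)\|\le4\big(\omega_\Phi(44\varepsilon_l)+1/l\big),\qquad\|y_v-y_w\|\ge1/44 .
\]
Since $\alpha\setminus\beta\notin\J$, we can let $l\to\infty$ inside $\alpha\setminus\beta$ with $\varepsilon_l\to0$. So $\Phi$ has no uniformly continuous inverse.
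\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\alpha\setminus\beta\in\J$, then Lemmas \ref{lem:sim} and \ref{lem:ideal} give
\[
X[\alpha]=Y[\alpha\cap\beta]\oplus X[\alpha\setminus\beta]\sim Y[\alpha\cap\beta]\oplus\ell_2=X[\alpha\cap\beta].
\]
The last space is a subspace of $X[\beta]$, so $S_{X[\alpha]}$ embeds uniformly into $S_{X[\beta]}$. Lemma \ref{lem:noembed} gives the converse, which proves the last assertion of the theorem.

If $\alpha\triangle\beta\in\J$, the same computation gives $X[\alpha]\sim X[\alpha\cap\beta]\sim X[\beta]$. Thus (1) implies (2) and (3).

Each of (2) and (3) gives uniform embeddings of $S_{X[\alpha]}$ into $B_{\ell_2(X[\beta])}$ and of $S_{X[\beta]}$ into $B_{\ell_2(X[\alpha])}$. In the case of (2) this is Theorem \ref{thm:stability}. Now (1) follows from Lemma \ref{lem:noembed}.

Finally, give $X[\N]$ an equivalent uniformly convex norm. By Lemma \ref{lem:sim}(1), none of the conclusions changes.
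\end{proof}

\section{A twisted Hilbert space}\label{sec:twisted}

A space $X$ is \emph{uniformly curved} \cite{PisierMemoir} if $\Delta_X(\varepsilon)\to0$ as $\varepsilon\to0$. Here $\Delta_X(\varepsilon)$ is the supremum of the norms on $L_2(X)$ of the operators which are contractions on $L_1$ and $L_\infty$ and have norm at most $\varepsilon$ on $L_2$. This property is preserved by isomorphisms, subspaces and quotients, and $\theta$-Hilbertian spaces have it.

Let $\mathcal F$ be the Calder\'on space of a couple $(X_0,X_1)$. The \emph{derived space} at $\theta$ is $\mathcal F/\mathcal F_\theta$, where $\mathcal F_\theta=\{f:f(\theta)=f'(\theta)=0\}$.

\begin{lemma}\label{lem:derived}
If $X_\theta$ is isomorphic to a Hilbert space, then the derived space at $\theta$ is uniformly curved.
\end{lemma}

\begin{proof}
For $w=\theta+is$, $s\ne0$, let $\mathcal F_w=\{f:f(\theta)=f(w)=0\}$. Since $X_w=X_\theta$, the space $\mathcal F/\mathcal F_w$ is isomorphic to $X_\theta\oplus X_\theta$. So it is $C_w$-isomorphic to a Hilbert space for some $C_w$.

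Let $\phi_w$ be a conformal map of the strip onto the disc which vanishes at $w$, chosen so that $\delta_w=\|\phi_w-\phi_\theta\|_\infty\to0$ as $w\to\theta$. We have $\mathcal F_w=\phi_\theta\phi_w\mathcal F$ and $\mathcal F_\theta=\phi_\theta^2\mathcal F$. Hence each $g\in\mathcal F_w$ is within $\delta_w\|g\|$ of the element $g\phi_\theta/\phi_w$ of $\mathcal F_\theta$.

Let $T$ be as in the definition of $\Delta_X(\varepsilon)$, and let $f\in L_2(\mathcal F)$ have norm $1$. Then $\|Tf\|\le1$, and $Tf$ is within $2C_w\varepsilon$ of some $g\in L_2(\mathcal F_w)$. Therefore
\[
\Delta_{\mathcal F/\mathcal F_\theta}(\varepsilon)\le2C_w\varepsilon+\delta_w(1+2C_w\varepsilon).
\]
Let $\varepsilon\to0$ and then $w\to\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
By the remarks above and Lemma \ref{lem:derived}, it suffices to find a twisted Hilbert space which is not uniformly curved. Fix a $d$-regular graph satisfying \eqref{eq:lps}, with vertex set $V$, adjacency matrix $Q$ and girth greater than $6e^{2d}$. Norms of functions on $V$ are $\ell_2$-norms.

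\emph{Splitting the adjacency matrix.} Let $|\Sigma|\le3e^{2d}$. Consider the bipartite graph which joins $u\in\Sigma$ to $w$, taken in a separate copy of $V$, when $u$ and $w$ are adjacent. It is a forest, because a cycle in it would give a closed non-backtracking walk of length at most $2|\Sigma|$.

Root each of its trees, and sort the edges according to the side on which the child lies. This splits the restriction of $Q$ to $\ell_2(\Sigma)$ as a sum $Q'_\Sigma+Q''_\Sigma$ of $0$--$1$ matrices. The matrix $Q'_\Sigma$ has at most one nonzero entry in each column, and $Q''_\Sigma$ has at most one in each row. In particular $\|Q'_\Sigma\|\le\sqrt d$.

On $\ell_2(\Sigma\cap\Sigma')$ we have $Q'_\Sigma-Q'_{\Sigma'}=Q''_{\Sigma'}-Q''_\Sigma$. This matrix has entries in $\{0,\pm1\}$, with at most two nonzero entries in each row and in each column. Hence
\begin{equation}\label{eq:split}
\|(Q'_\Sigma-Q'_{\Sigma'})a\|\le2\|a\|\qquad(a\in\ell_2(\Sigma\cap\Sigma')).
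\end{equation}

\emph{A slow truncation.} Let $\psi(s)=\min(1,\max(0,1-s/d))$. Consider the map of Kalton--Peck type \cite{KP}
\[
\Theta a=a\,\psi\big(\log(\|a\|/|a|)\big).
\]
The support of $\Theta a$ has at most $e^{2d}$ points. We claim that if $a+b+c=0$ and $r=\max(\|a\|,\|b\|,\|c\|)$, then
\begin{equation}\label{eq:kp}
\|\Theta a+\Theta b+\Theta c\|\le5r/d .
\end{equation}
Replacing $\|a\|$ by $r$ inside the logarithm changes $\Theta a$ by at most $\|a\|\log(r/\|a\|)/d\le r/d$, and the same holds for $b$ and $c$. After this replacement, consider a coordinate at which, say, $|c|$ is the largest of the three moduli. The sum at that coordinate has modulus at most
\[
\frac{|a|\log|c/a|+|b|\log|c/b|}d\le\frac{|c|}d .
\]
This proves \eqref{eq:kp}.

\emph{The quasi-linear map.} Put $\Omega_da=Q'_{\Sigma(a)}\Theta a$, where $\Sigma(a)$ is the support of $\Theta a$. This map is homogeneous. For $a+b+c=0$ let $\Sigma=\Sigma(a)\cup\Sigma(b)\cup\Sigma(c)$. By \eqref{eq:split} and \eqref{eq:kp},
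\[
\|\Omega_da+\Omega_db+\Omega_dc\|\le6r+\|Q'_\Sigma(\Theta a+\Theta b+\Theta c)\|\le11r .
\]
So $\Omega_d$ is quasi-linear with a constant independent of $d$.

Let $d$ run through an infinite set of admissible degrees, and let $H$ be the $\ell_2$-sum of the corresponding spaces $\ell_2(V)$. The maps $\Omega_d$, acting block by block, define a quasi-linear map $\Omega$ on the finitely supported vectors of $H$. Let $Z$ be the completion of the space of pairs for the quasi-norm
\[
\|(y,a)\|_\Omega=\|y-\Omega a\|+\|a\| .
\]
It is a twisted sum of two Hilbert spaces \cite{KP}. By Kalton's theorem \cite{Kalton3}, its quasi-norm is equivalent to a norm.

\emph{Failure of uniform curvature.} In the block of degree $d$ put $z_v=(0,\delta_v)$, so that $\|z_v\|_\Omega\le2$. Then
\[
(Tz)_w=(0,a_w)-(0,|V|^{-1}1_V),
\]
where $a_w$ is $1/d$ times the indicator of the set of neighbours of $w$. Since $|V|\ge e^{2d}$, we have $\Theta1_V=0$. So the second term has quasi-norm $|V|^{-1/2}$.

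On the other hand $\Theta a_w=\psi(\frac12\log d)a_w$, with $\psi(\frac12\log d)\ge3/4$. Row $w$ of $Q'_{\Sigma(a_w)}$ has at least $d-1$ entries equal to $1$. Therefore
\[
\|(0,a_w)\|_\Omega\ge|(\Omega_da_w)(w)|\ge\frac34\cdot\frac{d-1}d\ge\frac12 .
\]
So $\|T\|_Z$ stays bounded below as $d\to\infty$. But $T/2$ is a contraction on $\ell_1(V)$ and $\ell_\infty(V)$, and its norm on $\ell_2(V)$ is at most $1/\sqrt d$. Hence $Z$ is not uniformly curved.
\end{proof}

\section{Final remarks}

The scales of the complex method and of the discrete framework are Kadets continuous in their interior \cite{KO,Correa}. So if $\alpha\notin\J$, no finite chain of renormings and moves inside such scales leads from $X[\alpha]$ to $\ell_2$. This holds even if the method changes at each step and the endpoint spaces are not uniformly convex. In this sense no analogue of Pisier's extrapolation theorem can cover all uniformly convex spaces.

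By Lemma \ref{lem:sim}, the space of Theorem \ref{thm:twisted} satisfies $Z\sim\ell_2$. Hence uniform curvature is not a three-space property. It is determined neither by the Kadets component nor by the uniform structure of the sphere.

The proof of Theorem \ref{thm:stability} also works for real scalars, so Theorem \ref{thm:main} holds for the underlying real spaces. Theorem \ref{thm:stability} shows that the sphere of every space in the component of $\ell_2$ embeds uniformly into a Hilbert space. By a theorem of Cheng, Wang and Zhang \cite{CWZ}, all real spaces in this component therefore have Property (H) of Kasparov and Yu.

Two questions are not settled here. Theorem \ref{thm:stability} produces retracts of $\ell_2$-sums, and we do not know whether superreflexive spaces in one component always have uniformly homeomorphic spheres. Nor do we know whether every separable superreflexive space whose sphere is uniformly homeomorphic to $S_{\ell_2}$ lies in the component of $\ell_2$. Theorem \ref{thm:main} answers both questions affirmatively within the family $X[\alpha]$.

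\end{document}
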